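# Minimal dominating sets and hypergraph transversals with subexponential delay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We list the minimal transversals of a hypergraph with $n$ vertices and $m$ edges with delay $2^{O(\sqrt{n\log m}\,\log n)}$ and polynomial space. In particular, the minimal dominating sets of a graph can be listed with delay $2^{\tilde O(\sqrt n)}$. One algorithm therefore achieves the optimal exponential running time on every class of graphs.

More generally, for polynomially many edges and every rational $c\ge1$, we compute all $M$ minimal transversals in time $M^c\,2^{\tilde O(n^{1/(c+1)})}$. Under the Strong Exponential Time Hypothesis (SETH), the exponent $1/(c+1)$ is optimal for every $c$, and the exponent $1/2$ in the delay is optimal already for edges of size at most four. We also show that SETH excludes polynomial delay for edges of size at most three, which was the last open rank.

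## 1. Introduction

Let $\mathcal H$ be a family of $m$ distinct nonempty subsets (*edges*) of $[n]=\{1,\dots,n\}$. Its *rank* is the largest size of an edge. A *transversal* is a set that meets every edge. Write $\mathrm{Tr}(\mathcal H)$ for the family of inclusion-minimal transversals, and put $M=|\mathrm{Tr}(\mathcal H)|$. The minimal dominating sets of a graph are the minimal transversals of its closed neighborhoods.

The *delay* of an algorithm that lists solutions without repetition is the longest time before the first output, between two consecutive outputs, or after the last output. Logarithms are binary, and $\tilde O$ hides powers of $\log n$.

Abu-Khzam, Fernau and Mann [1] listed minimal Roman dominating functions with polynomial delay and polynomial space. They contrasted this with ordinary domination and hypergraph transversals, where the corresponding question had been open for four decades. Their method rests on a polynomial-time extension test, and the analogous test for domination is NP-hard. This paper addresses the underlying question: how small can the delay be for ordinary domination and for transversals?

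### Previous results

**Total time.** Let $N$ be the combined size of the input and output. Fredman and Khachiyan [10] gave an $N^{O(\log N/\log\log N)}$ algorithm. See [4, 7] for refinements concerning space and unbalanced sizes. Kobayashi, Kurita and Wasa [14] recently excluded time $N^{o(\sqrt{\log N/\log\log N})}$ under the Exponential Time Hypothesis. Elbassioni, Gajjala and Ray [8] gave a duality test matching that bound. With these algorithms, the time bound for the next solution grows with the number already found, which can be $2^{\Omega(n)}$.

**Delay, upper bounds.** Polynomial delay is known for rank two [12, 18] and for classes such as bounded degree [6]. Bounded rank admits incremental polynomial time [5, 6]. If all minimal transversals have size at most $h$, delay $m^{O(h)}\mathrm{poly}(n)$ is possible [3, 17]. To our knowledge, no algorithm with delay $2^{o(n)}$, or even with total time $M\cdot 2^{o(n)}$, was known for general graphs or for rank three, even with unlimited space.

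**Delay, lower bounds.** Building on [14], Mary [16] showed under SETH that rank $2t$, for $t\ge2$, admits no total time $M^c\,\mathrm{poly}(n)$ with $c<t$. This excludes polynomial delay for rank four. He left rank three open.

**Input-sensitive bounds.** Fomin, Grandoni, Pyatkin and Stepanov [9] list minimal dominating sets in time $O(1.7159^n)$, and some graphs have $15^{n/6}\approx1.5704^n$ such sets. Bounds of this kind are usually obtained by designing a separate branching algorithm for each graph class.

### New results

All our algorithms are deterministic. We assume $m\ge2$, since the other cases are trivial.

**Theorem 1 (subexponential delay).** Let $h$ be a given integer with $\log m\le h\le n$ that bounds the size of every minimal transversal; $h=n$ always qualifies. Put $\sigma=\lceil\sqrt{h\log m}\,\rceil$. Then $\mathrm{Tr}(\mathcal H)$ can be listed in space polynomial in $n$ and $m$, with delay
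$$(en/\sigma)^{O(\sigma)}.$$
In particular, the delay is $2^{O(\sqrt{n\log m}\,\log n)}$, and it is $2^{o(n)}$ whenever $m=2^{o(n)}$.

Applying this to closed neighborhoods, where $m\le n$, gives the following.

**Corollary 2.** The minimal dominating sets of an $n$-vertex graph can be listed with delay $2^{O(\sqrt n\log^{3/2}n)}$ and polynomial space. If the $n$-vertex graphs of a class have at most $f(n)$ minimal dominating sets, the algorithm runs in time $f(n)\,2^{o(n)}$ on that class.

Thus, on every graph class, the best exponential base for enumeration equals the growth rate of the number of solutions. Any counting bound, however it is proved, is now also a running-time bound.

**Theorem 3 (trade-off).** For every fixed rational $c\ge1$, $\mathrm{Tr}(\mathcal H)$ can be computed in time
$$M^c\cdot 2^{O(n^{1/(c+1)}\log^4 n\,\log m)}.$$

**Theorem 4 (lower bounds).** Assume SETH, and let $\alpha>0$.

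- **(a)** Let $c\ge1$ and $\alpha<1/(c+1)$. No algorithm computes $\mathrm{Tr}(\mathcal H)$ in time $M^c\,2^{O(n^\alpha)}$ for all hypergraphs of rank at most $2\lfloor c\rfloor+2$.
- **(b)** For rank at most three, no algorithm has total time $M\,2^{O(n^\alpha)}$ with $\alpha<1/4$, or total time $M^c\,\mathrm{poly}(n)$ with $c<3/2$.
- **(c)** No algorithm lists the minimal dominating sets of co-bipartite graphs with delay $2^{O(n^\alpha)}$ for $\alpha<1/6$.

Delay $d$ implies total time $O(Md)$. So, under SETH, the optimal exponent of $n$ in the logarithm of the delay is exactly $1/2$ for every fixed rank $r\ge4$, and also for polynomially many edges. The exponent $1/(c+1)$ in Theorem 3 is optimal for every $c$. Polynomial delay is possible for rank $r$ exactly when $r\le2$.

### Methods and credit

The main new step is an exchange lemma (Lemma 6). It recovers every minimal transversal, except the first, from a *single* earlier one, a few edges and a few vertices. We combine it with lexicographic generation [6, 12], reverse search [2] and alternating output [19].

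Private edges, descriptions by unions of few edges, and multiplicative weights also appear in the duality test of [8]. Our Lemma 7 is a weighted-majority argument in the tradition of [15].

For Theorem 4(a) we use the construction of [14], in the dual form used in [16]. The only change is to sparsify the formula and use a field of linear size, which makes the bound tight. Theorem 4(b) needs a new construction.

Apart from textbook facts, the only external result used is the Sparsification Lemma [11].

## 2. Preliminaries

For $X\subseteq[n]$, write $X_{>i}=X\setminus[i]$, where $[0]=\emptyset$. Order sets by
$$X\prec Y\iff \sum_{x\in X}2^x<\sum_{y\in Y}2^y .$$
Equivalently, $X\ne Y$ and the largest element of $X\triangle Y$ lies in $Y$.

For a transversal $W$, let $\gamma(W)$ be the $\prec$-least transversal contained in $W$. It is a minimal transversal, since proper subsets are $\prec$-smaller.

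The set $\gamma(W)$ can be computed in polynomial time. Scan $u=n,\dots,1$, and delete $u$ whenever the remaining set is a transversal. To see that this is correct, let $S$ be the result, and suppose that some transversal $T\subseteq W$ has $T\prec S$. Let $u=\max(S\triangle T)$, so $u\in S\setminus T$. When $u$ was scanned, the current set contained $T$. Hence $u$ would have been deleted, a contradiction.

**Lemma 5 (greedy covering).** Let $A\subseteq[n]$, let $(E_u)_{u\in B}$ be an indexed family of sets, let $\tau\ge1$ be an integer, and let $0<\sigma\le n$. At least one of the following holds.

1. Some collection of at most $\tau\lceil\log(n/\sigma)\rceil$ sets $E_u$ covers all but at most $\sigma$ elements of $A$.
2. There is a nonempty $X\subseteq A$ with $|E_u\cap X|<|X|/\tau$ for every $u\in B$.

*Proof.* Suppose that (2) fails. Then, as long as the uncovered part of $A$ is nonempty, some $E_u$ covers at least a $1/\tau$ fraction of it. Since $(1-1/\tau)^\tau\le1/2$, every $\tau$ such choices at least halve the uncovered part. This gives (1). ∎

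## 3. Subexponential delay

Let $h$ and $\sigma$ be as in Theorem 1, and note that $\log m\le\sigma\le h$. Put
$$\tau=\lceil h/\sigma\rceil,\qquad k=\tau\lceil\log(n/\sigma)\rceil,\qquad T_0=\gamma([n]).$$

A *description* is a triple $d=(i,\mathcal F,R)$ with
$$i\in[n],\qquad \mathcal F\subseteq\mathcal H,\quad |\mathcal F|\le k,\qquad R\subseteq[n],\quad |R|\le2\sigma+1 .$$
For $S\subseteq[n]$, define
$$W(S,d)=\Big(\big([i]\setminus\textstyle\bigcup\mathcal F\big)\cup S_{>i}\Big)\,\triangle\,R .$$
If this set is a transversal, put $S*d=\gamma(W(S,d))$. Otherwise $S*d$ is undefined.

**Lemma 6 (exchange lemma).** Given $T\in\mathrm{Tr}(\mathcal H)\setminus\{T_0\}$, one can compute in polynomial time a minimal transversal $\pi(T)\prec T$ such that $T=\pi(T)*d$ for some description $d$.

*Proof.* Start with $W_0=T$, and process $a=1,\dots,n$ in order.

- If $\gamma(W_{a-1}\cup\{a\})=T$, put $W_a=W_{a-1}\cup\{a\}$.
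- Otherwise call $a$ *blocked*, put $W_a=W_{a-1}$, and record $T_a=\gamma(W_{a-1}\cup\{a\})$.

No element of $T$ is blocked. Let $A_i$ be the set of blocked elements of $[i]$. For $0\le i\le n$,
$$W_i=([i]\setminus A_i)\cup T_{>i},\qquad \gamma(W_i)=T. \tag{1}$$
For $a\in A_i$, the set $T_a$ differs from $T$ and is the least transversal inside a superset of $T$. Hence
$$T_a\prec T,\qquad T_a\subseteq W_i\cup\{a\},\qquad (T_a)_{>i}\subseteq T_{>i}. \tag{2}$$

Call an index $i$ *good* if some $a\in A_i$ satisfies $|T_{>i}\setminus T_a|\le\sigma$. The index $0$ is not good, since $A_0=\emptyset$. By (1) and $T\ne T_0$ we have $A_n\ne\emptyset$, so $n$ is good.

Let $i$ be the least good index. Define $\pi(T)=T_a$ for the least $a$ witnessing that $i$ is good. This takes polynomial time, and $\pi(T)\prec T$ by (2).

It remains to find a description. Put $j=i-1$ and $B=T_{>j}$. For $u\in B$, the largest element of $(W_j\setminus\{u\})\triangle T$ is $u$, so $W_j\setminus\{u\}\prec T$. Since $\gamma(W_j)=T$, the set $W_j\setminus\{u\}$ is not a transversal. Thus there is an edge $E_u$ with
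$$E_u\cap W_j=\{u\},\qquad\text{and hence}\qquad E_u\cap[j]\subseteq A_j. \tag{3}$$
For $a\in A_j$, the transversal $T_a\subseteq W_j\cup\{a\}$ must meet $E_u$. Therefore
$$u\in B\setminus T_a\ \Longrightarrow\ a\in E_u. \tag{4}$$

Apply Lemma 5 to $A_j$ and $(E_u)_{u\in B}$. Suppose that its second alternative holds for a set $X$. By averaging, some $a\in X$ lies in $E_u$ for at most $|B|/\tau\le h/\tau\le\sigma$ indices $u$. By (4), $|B\setminus T_a|\le\sigma$. Then $j$ is good, contrary to the choice of $i$.

So the first alternative holds. By (3), there is a family $\mathcal F$ of at most $k$ edges such that $[j]\cap\bigcup\mathcal F$ is a subset of $A_j$ that omits at most $\sigma$ elements of $A_j$.

Now compare $W_i$ with $([i]\setminus\bigcup\mathcal F)\cup\pi(T)_{>i}$.

- Below $i$ they differ in at most $\sigma$ elements, by the choice of $\mathcal F$.
- They may differ at $i$.
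- Above $i$ they differ in at most $\sigma$ elements, by (2) and the choice of $\pi(T)$.

Let $R$ be their symmetric difference. Then $d=(i,\mathcal F,R)$ is a description, and $W(\pi(T),d)=W_i$. By (1), $\pi(T)*d=T$. ∎

### Proof of Theorem 1

**Counting descriptions.** Put $Q=(en/\sigma)^\sigma$. There are at most $Q$ subsets of $[n]$ of size at most $\sigma$. Each permitted $R$ is a union of three such sets. So the number $D$ of descriptions satisfies
$$D\le n(m+1)^kQ^3 .$$
Since $\tau\le2h/\sigma$ and $h\log m\le\sigma^2$, we have $k\log(m+1)=O(\sigma\log(en/\sigma))$. Also $n\le Q$ and $m\le2^\sigma\le Q$. Hence $D^2\,\mathrm{poly}(n,m)=Q^{O(1)}$.

**Navigating the solutions.** Because $\pi(T)\prec T$, the map $\pi$ is the parent function of a tree on $\mathrm{Tr}(\mathcal H)$ rooted at $T_0$. Order the descriptions lexicographically. Call $d$ *valid for* a node $S$ if

- $S*d$ is defined and differs from $T_0$,
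- $\pi(S*d)=S$, and
- no earlier description $d'$ has $S*d'=S*d$.

By Lemma 6, the valid descriptions for $S$ correspond bijectively to the children of $S$. Validity can be tested in time $D\,\mathrm{poly}(n,m)$ and polynomial space.

The first child of a node is found by scanning the descriptions. To find the next sibling of $T$, compute $S=\pi(T)$, find the first $d$ with $S*d=T$, and scan for the next valid description. Thus the parent, first child and next sibling can each be found, or shown not to exist, in time $D^2\,\mathrm{poly}(n,m)$ and polynomial space.

These operations suffice for a depth-first traversal without a stack. We store only the current node, the parity of its depth, and whether we are entering or leaving it.

**Scheduling the output.** Output a node of even depth when it is entered, and a node of odd depth when it is left. Two consecutive events of the traversal have one of four forms:

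- enter a node, then enter its child;
- enter a leaf, then leave it;
- leave a node, then enter its sibling;
- leave a node, then leave its parent.

In each case exactly one of the two events produces an output. Every node is output exactly once, and the delay is $Q^{O(1)}$.

Finally, take $h=n$. If $\log m=o(n)$, then $\sigma=o(n)$, and so $\sigma\log(en/\sigma)=o(n)$. ∎

## 4. The trade-off

The case $c=1$ of Theorem 3 follows from Theorem 1. Fix a rational $c>1$. In this section the parameters are
$$\lambda=\lceil\log n\rceil,\qquad s=\lceil n^{1/(c+1)}\rceil,\qquad \tau=5s\lambda^2,\qquad k=\tau(\lambda+1).$$
We may assume $1+1/\lambda\le c$, since otherwise $n$ is bounded by a constant.

Say that a set $B$ is *well covered* by a family $\mathcal G$ if there is a nonempty finite indexed family $(G_a)_{a\in X}$ of members of $\mathcal G$ such that

- every $G_a$ is a subset of $B$, and
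- each $u\in B$ is missing from $G_a$ for at most $|X|/\tau$ indices $a$.

We first show how to list well-covered sets, and then reduce the computation of $\mathrm{Tr}(\mathcal H)$ to that task.

### 4.1 Listing well-covered sets

**Lemma 7.** Given a family $\mathcal G$ of $g\ge1$ subsets of $[n]$, one can produce in time $g^c\,2^{O(s)}$ a list that contains every subset of $[n]$ well covered by $\mathcal G$.

*Proof.* Put $\kappa=2^\lambda\ge n$ and $b=\lfloor(\log g)/\lambda^2\rfloor$.

We build a binary tree whose nodes at depth $u$ specify a subset of $[u]$. Each node carries some members of $\mathcal G$, its *survivors*, each with an integer *credit* between $0$ and $b$. A survivor with credit $z$ has weight $\kappa^z$. The weight $\Phi$ of a node is the total weight of its survivors. At the root, all members of $\mathcal G$ survive with credit $b$, so the root has weight
$$\Phi_0=g\kappa^b\le g^{1+1/\lambda}.$$

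Consider a node of depth $u-1<n$ and weight $\Phi$. Let $\xi\Phi$ be the total weight of its survivors that do not contain $u$.

- The child that excludes $u$ keeps exactly the survivors that do not contain $u$, with unchanged credits. Its weight is $\xi\Phi$.
- If $\xi<1/s$, the child that includes $u$ keeps all survivors and credits. Its weight is $\Phi$.
- If $\xi\ge1/s$, the step to the child that includes $u$ is *charged*. Each survivor not containing $u$ loses one credit, and is discarded if its credit becomes negative. The other survivors are unchanged. The child has weight at most $(1-\xi+\xi/\kappa)\Phi$.

Nodes without survivors are dropped. We output the sets specified by the nodes at depth $n$.

**Completeness.** Let $B$ be well covered by $(G_a)_{a\in X}$. Suppose that the path specifying $B$ reaches a dropped node. Let $L\subseteq B$ be the set of elements at which this path takes a charged step, up to and including its final step.

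A charged step multiplies the weight by at most $1-1/(2s)\le2^{-1/(2s)}$. No step increases the weight, and the last retained node has weight at least $1$. Hence $|L|\le1+2s\log\Phi_0$. Moreover,
$$\log\Phi_0=\log g+b\lambda<2(b+1)\lambda^2 .$$
It follows that $|L|<\tau(b+1)$.

By averaging, some $G_a$ misses at most $|L|/\tau<b+1$ elements of $L$. So it survives all the charged steps. It also survives every excluding step, because $G_a\subseteq B$. This contradicts the dropping of the node.

**Running time.** Put $p=c/(1+1/\lambda)$, so $1\le p\le c$. Let $\Phi'$ and $\Phi''$ be the weights of the children of a node of weight $\Phi$. If $\xi<1/s$, then
$$(\Phi')^p+(\Phi'')^p\le(1+s^{-p})\,\Phi^p .$$
Otherwise,
$$(\Phi')^p+(\Phi'')^p\le(\Phi'+\Phi'')^p\le(1+1/\kappa)^p\,\Phi^p .$$
Thus, on each level of the tree,
$$\sum\Phi^p\le\Phi_0^p\exp(ns^{-p}+np/\kappa)\le g^c\exp(ns^{-p}+c).$$

We have $c-p=p/\lambda\le c/\lambda$ and $s\le2^\lambda$, so $s^{c-p}\le2^c$. Also $n\le s^{c+1}$. Hence $ns^{-p}\le2^cs$.

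A retained node has at most $\Phi\le\Phi^p$ survivors. The total number of survivors over all nodes is therefore $g^c2^{O(s)}$. The work per survivor is polynomial in $n$, which is absorbed by $2^{O(s)}$. ∎

### 4.2 A recurrence for suffixes

Split $[n]$ recursively into halves, down to singletons. Call the resulting intervals, including $[n]$, *dyadic*. Any two are nested or disjoint. For each $v\in[n]$, the maximal dyadic intervals avoiding $v$ partition $[n]\setminus\{v\}$ into at most $\lambda$ parts.

Let $0\le i\le n$ and $A\subseteq[i]$.

- $A$ is *$i$-plain on* an interval $I$ if $A\cap I=I\cap[i]\cap\bigcup\mathcal F$ for some $\mathcal F\subseteq\mathcal H$ with $|\mathcal F|\le k$.
- $A$ is *$i$-simple with pivot* $v\in[n]$ if it is $i$-plain on every dyadic interval avoiding $v$. It is *$i$-simple* if it has some pivot.

Plainness passes to subintervals. So the $i$-simple sets are generated by choosing $v$, the membership of $v$, and a family $\mathcal F$ for each maximal dyadic interval avoiding $v$. There are at most $2n(m+1)^{k\lambda}$ choices.

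Say that an $i$-simple set $A$ *supports* a set $B\subseteq[n]\setminus[i]$ if
$$W=([i]\setminus A)\cup B$$
is a transversal, and $W\setminus\{u\}$ is not a transversal for any $u\in B$. Let $\mathcal S_i$ be the family of sets $B$ supported by some $i$-simple set. Then:

- $\mathcal S_0=\mathrm{Tr}(\mathcal H)$ and $\mathcal S_n=\{\emptyset\}$.
- $|\mathcal S_i|\le M$, because a supported set satisfies $B=\gamma(W)_{>i}$.
- Membership in $\mathcal S_i$ can be tested in time $2^{O(k\lambda\log m)}$, by trying all $i$-simple sets.

**Lemma 8.** Let $i<n$ and $B\in\mathcal S_i$. Then $B\setminus\{i+1\}\in\mathcal S_{i+1}$, or $B$ is well covered by $\{B'\in\mathcal S_i:|B'|<|B|\}$.

*Proof.* Choose a smallest $i$-simple set $A$ supporting $B$. Let $v$ be a pivot of $A$, and put $W=([i]\setminus A)\cup B$.

Suppose first that $A$ is $i$-plain on $[n]$. Then $[i+1]\setminus W$ is $(i+1)$-simple with pivot $i+1$. It supports $B\setminus\{i+1\}$, with the same transversal $W$. This is the first conclusion.

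Otherwise, let $I$ be the smallest dyadic interval containing $v$ on which $A$ is not $i$-plain. We claim that
$$A\setminus\{a\}\text{ is $i$-simple with pivot $a$, for every }a\in A\cap I. \tag{5}$$
Let $I'$ be a dyadic interval avoiding $a$. If $v\notin I'$, then $A$ is $i$-plain on $I'$ because $v$ is a pivot. If $v\in I'$, then $I'\subsetneq I$, and $A$ is $i$-plain on $I'$ by the choice of $I$. Removing $a$ does not change $A\cap I'$. This proves (5).

For each $u\in B$, choose an edge $E_u$ with $E_u\cap W=\{u\}$. Then $E_u\cap[i]\subseteq A$. If at most $k$ of these edges covered $A\cap I$, then $A$ would be $i$-plain on $I$. So Lemma 5, applied to $A\cap I$ with $\sigma=1/2$, gives a nonempty $X\subseteq A\cap I$ such that
$$|E_u\cap X|<|X|/\tau\quad\text{for all }u\in B .$$

For $a\in X$, let $B_a$ be an inclusion-minimal subset of $B$ such that $([i]\setminus A)\cup\{a\}\cup B_a$ is a transversal. By (5), $A\setminus\{a\}$ supports $B_a$, so $B_a\in\mathcal S_i$. By the minimality of $A$, we have $B_a\ne B$.

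If $u\in B\setminus B_a$, then this transversal can meet $E_u$ only in $a$, so $a\in E_u$. Hence each $u\in B$ is missing from $B_a$ for fewer than $|X|/\tau$ indices $a$. This is the second conclusion. ∎

### Proof of Theorem 3

Compute $\mathcal S_{n-1},\dots,\mathcal S_0$ in this order. Within $\mathcal S_i$, compute the members of size $j=0,1,\dots,n$ in turn. The candidates for size $j$ are

- the sets $B'$ and $B'\cup\{i+1\}$ for $B'\in\mathcal S_{i+1}$, and
- the sets listed by Lemma 7 for the family of members of $\mathcal S_i$ of size less than $j$, if that family is nonempty.

Keep the candidates of size $j$ that pass the membership test, and remove duplicates by sorting. By Lemma 8, no member is missed.

There are $O(n^2)$ rounds, each with $M^c2^{O(s)}$ candidates. Each test takes time $2^{O(k\lambda\log m)}$, and $k\lambda=O(s\lambda^4)$. This gives the stated bound. ∎

## 5. Lower bounds

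SETH states that for every $\delta>0$ there is a $w$ such that $w$-SAT on $\nu$ variables cannot be solved in time $O(2^{(1-\delta)\nu})$.

The Sparsification Lemma [11] states that for all $w$ and $\eta>0$ there is an integer $\Delta\ge1$ with the following property. Every $w$-CNF on $\nu$ variables can be rewritten, in time $2^{\eta\nu}\mathrm{poly}(\nu)$, as a disjunction of at most $2^{\eta\nu}$ $w$-CNFs on the same variables, each with at most $\Delta\nu$ clauses.

To refute SETH, it therefore suffices to find one constant $\rho'<1$ such that, for every fixed $\Delta$, satisfiability of CNFs with at most $\Delta\nu$ clauses can be decided in time $2^{\rho'\nu}\mathrm{poly}(\nu)$.

Fix such a formula $\varphi$, with clauses numbered $1,\dots,\ell$, where $1\le\ell\le\Delta\nu$. Fix a rational $\beta>1$. Asymptotic notation below may depend on $\beta$ and $\Delta$, and we assume that $\nu$ is large.

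### 5.1 The common setup

Split the variables into $K=\lceil\nu/b\rceil$ blocks of size at most $b$, where $b$ will be specified below. The vertex set is a disjoint union $V=V_1\cup\dots\cup V_K$. Each vertex of $V_i$ carries an assignment to block $i$, and every such assignment occurs.

Let $C_j$ be the set of vertices whose assignment satisfies a literal of clause $j$. A *pair* will mean two distinct vertices in the same $V_i$. Then $\varphi$ is satisfiable if and only if some pair-free set meets every $C_j$.

A set is *independent* if it contains no edge. Minimal transversals are the complements of maximal independent sets. Both constructions below take polynomial time and satisfy:

> $(*)$ Every edge contains a pair, and every independent set that meets all the $C_j$ is pair-free.

By $(*)$, pair-free sets are independent. Hence **$\varphi$ is satisfiable if and only if some maximal independent set meets every $C_j$.** So satisfiability can be read off from $\mathrm{Tr}(\mathcal H)$. It remains to make $M$ small when $\varphi$ is unsatisfiable.

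### 5.2 Few vertices

The following is the construction of [14, 16] with different parameters.

**Lemma 9.** There is a hypergraph satisfying $(*)$, of rank at most $2\lceil\beta\rceil$ and with $n\le\nu^{1+\beta}$, such that
$$M\le2^{(1/\beta+o(1))\nu}$$
if $\varphi$ is unsatisfiable. If $\beta\le2$, then also $m\le\nu^{2+4\beta}$.

*Proof.* Put $b=\lfloor\beta\log\nu\rfloor$ and $t=\lceil\beta\rceil$. Choose a prime $q$ with $\Delta\nu<q\le2\Delta\nu$. Let $|V_i|=2^b\le q^t$. Label the vertices $x$ of each $V_i$ by distinct polynomials $f_x$ over $\mathbb F_q$ of degree less than $t$.

A pair $P=\{x,y\}$ *splits* $j\in[\ell]$ if $f_x(j)\ne f_y(j)$. Let $Z(P)$ be the set of indices that $P$ does not split. Then $|Z(P)|\le t-1$. The edges are all sets
$$P\cup\bigcup_{j\in Z(P)}X_j,$$
where $P$ is a pair, and each $X_j$ is either a single vertex of $C_j$ or a pair that splits $j$.

The rank is at most $2t$, and $n=K2^b\le\nu^{1+\beta}$. The number of pairs and single vertices together is at most $K2^{2b}\le\nu^{1+2\beta}$. This gives the bound on $m$ when $t=2$.

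Say that a set *handles* $j$ if it meets $C_j$ or contains a pair that splits $j$. By construction, a set contains an edge exactly when it contains a pair and handles every $j$. This proves $(*)$.

Suppose that $\varphi$ is unsatisfiable, and let $J$ be a maximal independent set. Then $J$ fails to handle some $j$. Indeed, this follows from independence if $J$ contains a pair, and from unsatisfiability if it does not.

Choose $y_1,\dots,y_K\in\mathbb F_q$ with $f_x(j)=y_i$ for all $x\in J\cap V_i$. Then
$$J\subseteq\Big(\bigcup_i\{x\in V_i:f_x(j)=y_i\}\Big)\setminus C_j .$$
The right side does not handle $j$, so it is independent and equals $J$. Therefore $M\le\ell q^K=2^{(1/\beta+o(1))\nu}$. ∎

### 5.3 Rank three

For $t=2$, the edges of size four in Lemma 9 force all blocks to use the same index $j$. To avoid those edges, we let each block use its own index. We also choose a geometry without triangles, so that each block has few choices.

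**Lemma 10.** There is a hypergraph satisfying $(*)$, of rank at most three and with $n=O(\nu^{1+3\beta})$, such that
$$M\le2^{\left(\frac{2\beta+1}{3\beta}+o(1)\right)\nu}$$
if $\varphi$ is unsatisfiable.

*Proof.* Choose a prime $q=\Theta(\nu^\beta)$ with $q>\ell$, and put $b=\lfloor3\log q\rfloor$. Let each $V_i$ be a copy of $\mathbb F_q^3$, mapped onto the assignments of block $i$. Then $n=Kq^3=O(\nu^{1+3\beta})$.

For $j\in[\ell]$, put $d_j=(1,j,j^2)$. By the Vandermonde determinant, any set of at most three of these vectors is linearly independent. A pair $\{x,y\}$ has *direction* $j$ if $x-y$ is a multiple of $d_j$. A pair has at most one direction. The edges are

- every pair that has no direction, and
- every set $P\cup\{z\}$, where $P$ is a pair of direction $j$ and $z\in C_j$ (possibly $z\in P$).

Thus $J$ is independent exactly when every pair in $J$ has a direction $j$ with $J\cap C_j=\emptyset$. This proves $(*)$.

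Suppose that $\varphi$ is unsatisfiable, and let $J$ be a maximal independent set. By $(*)$, $J$ misses some $C_{j_0}$.

We claim that each $J\cap V_i$ lies on an affine line $L_i$ parallel to some $d_{j(i)}$ with $J\cap C_{j(i)}=\emptyset$. If $|J\cap V_i|\le1$, take $j(i)=j_0$. Otherwise, take the line through two distinct points $x,y\in J\cap V_i$. For any third point $z\in J\cap V_i$, the differences $x-y$, $y-z$ and $z-x$ are nonzero multiples of vectors $d_j$, and they sum to zero. If their three directions were not all equal, some direction would occur exactly once, contradicting linear independence. So $z$ lies on the line, and the claim holds.

It follows that
$$J\subseteq\Big(\bigcup_iL_i\Big)\setminus\bigcup_iC_{j(i)} .$$
The right side is independent, since its pairs in $V_i$ have direction $j(i)$ and it misses $C_{j(i)}$. So it equals $J$, and $J$ is determined by $L_1,\dots,L_K$.

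There are $q^2$ lines parallel to each $d_j$. Hence $M\le(\ell q^2)^K$. The bound follows from
$$\log(\ell q^2)\le(2\beta+1+o(1))\log\nu,\qquad K=\frac{(1+o(1))\,\nu}{3\beta\log\nu}. \qquad ∎$$

### Proof of Theorem 4

In each case we show that the supposed algorithm, applied to the instance built from an unsatisfiable $\varphi$, halts in time $2^{(\rho+o(1))\nu}$, where $\rho<1$ does not depend on $\Delta$.

This suffices. Fix a rational $\rho'\in(\rho,1)$, and run the algorithm for $2^{\rho'\nu}$ steps. If it does not halt, $\varphi$ is satisfiable. If it halts, read off satisfiability from its output, as in Section 5.1. This refutes SETH.

**(a)** Choose $\beta$ with $c<\beta<\lfloor c\rfloor+1$ and $\alpha(1+\beta)<1$, and use Lemma 9. The rank is at most $2\lfloor c\rfloor+2$, and $n^\alpha=o(\nu)$. We may take $\rho=c/\beta$.

**(b)** Use Lemma 10. For the first claim, choose $\beta>1$ with $\alpha(1+3\beta)<1$. Then $n^\alpha=o(\nu)$, and we may take $\rho=(2\beta+1)/(3\beta)<1$. For the second claim, we may assume $c\ge1$. Choose $\beta$ so large that $\rho=c(2\beta+1)/(3\beta)<1$.

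**(c)** Choose $\beta\in(1,2)$ with $\alpha(2+4\beta)<1$, and use Lemma 9. If $\mathcal H$ has no edges, then $V$ is the only maximal independent set and we decide satisfiability directly.

Otherwise, use the reduction of Kanté, Limouzy, Mary and Nourine [13]. Take a clique on $V\cup\{z\}$, where $z$ is a new vertex, and a second clique with one vertex for each edge of $\mathcal H$. Join $x\in V$ to $E\in\mathcal H$ when $x\in E$. This graph is co-bipartite and has $O(\nu^{2+4\beta})$ vertices.

Every dominating set meets the first clique, because it dominates $z$. So a minimal dominating set that meets the second clique has exactly two vertices. A subset of $V\cup\{z\}$ dominates exactly when its intersection with $V$ is a transversal. Hence the minimal dominating sets are the members of $\mathrm{Tr}(\mathcal H)$, together with polynomially many two-element sets that meet the second clique.

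The supposed delay on this graph is $2^{o(\nu)}$, so we may take $\rho=1/\beta$. ∎

## 6. What remains open

Under SETH, the optimal delay exponent is $1/2$ for every fixed rank at least four. Our bounds do not meet in two cases. For rank three the exponent lies between $1/4$ and $1/2$, and for domination in graphs it lies between $1/6$ and $1/2$.

We have not improved the numerical bound $1.7159^n$ of [9]. By Corollary 2, finding the best exponential base for listing minimal dominating sets is now purely a question of counting them.
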